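\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Fr}{\mathrm{Frob}}
\newcommand{\lk}{\mathrm{lk}}

\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\newtheorem*{Example}{Example}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}

\begin{document}

\title[On the zeros of $p$-adic $L$-functions]{On the zeros and the universality of the $p$-adic $L$-functions of characters of order $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every odd prime $p$, we prove that the zeros of the Kubota--Leopoldt $p$-adic $L$-functions are dense; in particular, $p$-adic Siegel zeros exist. We deduce this from a $p$-adic universality theorem for the Dirichlet characters of order $p$.
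\end{abstract}


\maketitle

\section*{Introduction}

By the main conjecture of Iwasawa theory, the zeros of a Kubota--Leopoldt $p$-adic $L$-function $L_p(s,\chi)$ describe the eigenvalues of a Galois automorphism on an Iwasawa module. Little is known about where they lie. They avoid the negative integers, and they avoid $s=1$ by Brumer's theorem \cite{Brumer}. Many of them have been computed \cite{EM}, and the random matrix model of Ellenberg, Jain and Venkatesh \cite{EJV} suggests that they obey no analogue of the Riemann hypothesis.

This leads to the problem of zero-free regions: \emph{for a fixed prime $p$, is there a disc on which none of the functions $L_p(s,\chi)$ vanishes?} For discs centered at $s=1$ this is the $p$-adic version of the problem of Siegel zeros. It was studied by Washington \cite{W2,W3} and by Shanks, Sime and Washington \cite{SSW}, who obtained zeros close to $1$ for $p=2$ and $p=3$ from explicit families of quadratic and cubic fields. We know of no such result for $p\geq 5$, and of no prime for which the zeros were known to be dense. The difficulty is that a small value of $L_p(s,\chi)$ does not force a nearby zero, since the number of zeros is unbounded as $\chi$ varies.

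\medskip

We solve the problem for every odd $p$ by prescribing the whole function. Fix a primitive $p$-th root of unity $\zeta\in\C_p$, and put $\OO=\Z_p[\zeta]$ and $\pi=\zeta-1$. Let $\chi$ be a Dirichlet character of order $p$ and of conductor prime to $p$. There is a power series $H_\chi\in\OO[[T]]$ such that
$$L_p(s,\chi)=H_\chi\big((1+p)^{1-s}-1\big).$$
If the conductor of $\chi$ has $t$ prime factors, then $H_\chi$ lies in $(\pi,T)^{t-1}$ (see Proposition \ref{prop_det}). We therefore normalize it by setting
$$\LL_\chi=\pi^{1-t}H_\chi .$$

Our main result is a $p$-adic counterpart of Voronin's universality theorem \cite{Voronin}, in the form due to Gonek \cite{Gonek} and Bagchi \cite{Bagchi} where the character varies.

\begin{Theorem}\label{TheoremA}
Let $p$ be an odd prime and let $g\in\OO[[T]]$. There is a sequence $(\chi_k)$ of Dirichlet characters of order $p$ and of conductor prime to $p$ such that $\LL_{\chi_k}$ converges to $g$, uniformly on the disc $|T|\leq\rho$ of $\C_p$ for every $\rho<1$.
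\end{Theorem}

Taking for $g$ a polynomial, we find that there is no zero-free region.

\begin{Theorem}\label{TheoremB}
Let $p$ be an odd prime, and let $\chi$ run over the Dirichlet characters of order $p$ and of conductor prime to $p$. Then:
\begin{enumerate}
\item[$(i)$] every distinguished polynomial of $\OO[T]$ is a limit of distinguished polynomials of the same degree, each of which divides some $H_\chi$;
\item[$(ii)$] the zeros of the series $H_\chi$ are dense in the open unit disc of $\C_p$;
\item[$(iii)$] the zeros of the functions $L_p(s,\chi)$ are dense in their domain $|s|<p^{(p-2)/(p-1)}$.
\end{enumerate}
\end{Theorem}

\begin{Example}
Apply $(i)$ to $T^d$. For every $d\geq1$ and every $\delta>0$, there is a character $\chi$ of order $p$ such that $L_p(s,\chi)$ has at least $d$ zeros, counted with multiplicity, in $0<|s-1|<\delta$.
\end{Example}

In the proof we write $H_\chi$ as a determinant of Fox derivatives of Frobenius elements. This is the analogy between Iwasawa and Alexander polynomials, for which see Morishita \cite{Morishita} and Mizusawa \cite{Mizusawa}. The Chebotarev density theorem lets us prescribe the Frobenius of a new prime in the extension cut out by the earlier ones, but the new prime also brings terms over which we have no control. We overcome this by letting the earlier primes vary in a large product of sets, on which each uncontrolled term depends on fewer coordinates than the prescribed one. This idea is due to Smith \cite{Smith}, and it was applied to class groups of cyclic fields of degree $p$ by Koymans and Pagano \cite{KP}. Here it is applied to all the coefficients of an $L$-function at once, and it requires no analytic estimate.

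\medskip

Section \ref{section_gen} gathers the facts we need on Galois groups and $p$-adic $L$-functions. Theorems \ref{TheoremA} and \ref{TheoremB} are proved in Section \ref{section_proofs}. Section \ref{section_remarks} gives two consequences and describes the limits of the method.

\medskip

\noindent{\bf Notations.} The prime $p$ is always odd, and $|p|=1/p$.

$\bullet$ A prime number is \emph{admissible} if it is congruent to $1$ modulo $p$. The letter $S$ denotes a finite set of admissible primes.

$\bullet$ $\Q_\infty$ is the cyclotomic $\Z_p$-extension of $\Q$, and $\Gamma=\Gal(\Q_\infty/\Q)$ is identified with $1+p\Z_p$.

$\bullet$ For $q$ admissible, $a_q\in\Z_p\setminus\{0\}$ is defined by $q=(1+p)^{a_q}$.

$\bullet$ Commutators are $[v,w]=vwv^{-1}w^{-1}$.

\section{Generalities on Galois groups and $p$-adic $L$-functions}\label{section_gen}

\subsection{On the pro-$p$ groups $G_S$}

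Let $\Q(p)$ be the maximal pro-$p$ extension of $\Q$. Fix an element $\gamma$ of an inertia group at $p$ of $\Q(p)/\Q$ whose image in $\Gamma$ is $1+p$. For each admissible prime $q$ that we use, we choose a place of $\Q(p)$ above $q$, a generator $\tau_q$ of its inertia group, and an arithmetic Frobenius $\Fr_q$ at this place. For $s\neq q$ admissible, the linking number $\lk(q,s)\in\F_p$ is defined by the condition that $\Fr_q$ acts as $\tau_s^{\lk(q,s)}$ on the subfield of degree $p$ of $\Q(\mu_s)$.

Let $G_S$ be the Galois group of the maximal pro-$p$ extension of $\Q$ unramified outside $S\cup\{p\}$. Let $F_S$ be the free pro-$p$ group on the symbols $\gamma$ and $\tau_q$, $q\in S$.

\begin{theo}[Koch {\cite[\S 11.4]{Koch}}]\label{theo_Koch}
The natural map $F_S\to G_S$ is surjective. If $\sigma_q\in F_S$ is a lift of $\Fr_q$, then its kernel $\mathcal R$ is generated as a closed normal subgroup by the elements
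$$\omega_q=\sigma_q\tau_q\sigma_q^{-1}\tau_q^{-q},\qquad q\in S.$$
\end{theo}

Any lifts may be used, since $\omega_q$ does not depend on them modulo $[\mathcal R,F_S]$. For $S'\subset S$, let $F_S\to F_{S'}$ be the map that sends $\tau_q$ to $1$ for $q\notin S'$.

\begin{lemm}\label{lemm_lift}
If $\sigma\in G_S$ and $w\in F_{S'}$ have the same image in $G_{S'}$, then some element of $F_S$ maps to both $\sigma$ and $w$.
\end{lemm}

\begin{proof}
The kernel of $G_S\to G_{S'}$ is normally generated by the $\tau_q$ with $q\notin S'$. Hence it is the image of the kernel of $F_S\to F_{S'}$.
\end{proof}

We identify $\Z_p[[F_S]]$ with the algebra of noncommutative power series in $X=\gamma-1$ and $Y_s=\tau_s-1$, $s\in S$. For a word $W$ in these letters, the \emph{weight} $|W|$ is the number of letters other than $X$, and $\deg W$ is the number of letters $X$. Write the Magnus expansion of $\sigma_q$ as $\sum_W\varepsilon(q;W)\,W$. Its Fox derivatives are
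$$\frac{\partial\sigma_q}{\partial\gamma}=\sum_W\varepsilon(q;WX)\,W,\qquad \frac{\partial\sigma_q}{\partial\tau_s}=\sum_W\varepsilon(q;WY_s)\,W .$$
The part of weight $0$ of $\sigma_q$ is $(1+X)^{a_q}$. We denote by $\xi(q,s)\in\F_p[[T]]$ the image of $\partial\sigma_q/\partial\tau_s$ under the map that sends $\gamma$ to $1+T$ and all the $\tau_r$ to $1$. Its constant term is $\varepsilon(q;Y_s)$ modulo $p$, which equals $\lk(q,s)$ when $s\neq q$.

\subsection{Choosing primes}

The first lemma provides primes that are unlinked in a layer of $\Q_\infty$. It rests on the criterion of Gras and Munnier \cite{GM}, whose short proof we include.

\begin{lemm}\label{lemm_unlinked}
Let $N\geq1$. There is an infinite set $\mathcal P$ of primes congruent to $1$ modulo $p^{N+1}$ such that
$$\xi(q,r)\equiv0 \pmod{T^{p^N}}$$
for all distinct $q,r\in\mathcal P$, every $S$ containing $q$ and $r$, and every lift $\sigma_q$.
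\end{lemm}

\begin{proof}
Let $K\subset\Q_\infty$ be the layer of degree $p^N$. We construct $\mathcal P$ one prime at a time, with the following property. For each prime $\mathfrak r$ of $K$ above some $r\in\mathcal P$, there is a cyclic extension $E_{\mathfrak r}/K$ of degree $p$, ramified exactly at $\mathfrak r$, in which all the primes above $\mathcal P\setminus\{r\}$ split.

Let $Z$ be the set of primes of $K$ above the primes already chosen. Let $V$ be the group of elements of $K^\times$ whose valuations outside $Z$ are divisible by $p$; the group $V/K^{\times p}$ is finite. Choose a new prime $r$ that splits completely in $K(\mu_{p^{N+1}},V^{1/p})$ and in all the fields $E_{\mathfrak q}$ already constructed. Let $\mathfrak r\mid r$. Consider the quotient of the id\`ele class group of $K$ by the $p$-th powers, the groups $K_v^\times$ for $v\in Z$ or $v\mid\infty$, and the local units at the primes other than $\mathfrak r$. A local unit at $\mathfrak r$ that dies in this quotient is, up to a $p$-th power, the image of an element of $V$. It is then a $p$-th power, by the choice of $r$. So the local units at $\mathfrak r$ have nontrivial image, and class field theory gives $E_{\mathfrak r}$.

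Now let $q\neq r$ be in $\mathcal P$, and let $\mathfrak r$ lie below the chosen place at $r$. The kernel $U$ of $F_S\to\Gal(K/\Q)$ is generated by $\gamma^{p^N}$ and the $\gamma^b\tau_s\gamma^{-b}$ with $0\leq b<p^N$, which all map to inertia elements. The character $\varphi:U\to\F_p$ of $E_{\mathfrak r}$, normalized by $\varphi(\tau_r)=1$, vanishes on all these generators except $\tau_r$. For $w\in U$, the image of $\partial w/\partial\tau_r$ in $\F_p[\Gal(K/\Q)]=\F_p[T]/(T^{p^N})$ is therefore
$$\sum_{0\leq b<p^N}\varphi(\gamma^{-b}w\gamma^b)\,\gamma^b,$$
because both expressions are additive in $w$ and agree on the generators. For $w=\sigma_q$ this sum is zero, as every prime above $q$ splits in $E_{\mathfrak r}$.
\end{proof}

The second lemma prescribes a Frobenius element in a finite quotient of $G_S$. We will apply it to a product of commutators; Lim and Maire \cite{LM} prescribe a single commutator in this way to obtain a Demushkin relation.

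\begin{lemm}\label{lemm_Cheb}
Let $S_1\subset S$, let $f\in F_S$, and let $U$ be an open normal subgroup of $F_S$. There is an admissible prime $\ell\notin S$ such that, for a suitable choice of the place above $\ell$ and of $\tau_\ell$:
\begin{enumerate}
\item[$(a)$] the image of $\Fr_\ell$ in $G_S$ is the image of an element of $fU$;
\item[$(b)$] $\lk(r,\ell)=1$ for $r\in S_1$, and $\lk(r,\ell)=0$ for $r\in S\setminus S_1$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $L/\Q$ be the finite $p$-extension fixed by the image of $U$, and let $L'=\Q(\zeta,r^{1/p}: r\in S)$. As $p$ is odd, the group $\Gal(L'/\Q)\simeq\mu_p^S\rtimes\F_p^\times$ has no nontrivial $p$-quotient, so $L\cap L'=\Q$. By the Chebotarev density theorem there is a place, above a prime $\ell\notin S\cup\{p\}$, whose Frobenius acts on $L$ as $f$, fixes $\zeta$, multiplies $r^{1/p}$ by $\zeta$ for $r\in S_1$, and fixes $r^{1/p}$ for $r\in S\setminus S_1$. Then $\ell$ is admissible and $(a)$ holds. In $\F_\ell^\times/\F_\ell^{\times p}$ the elements of $S\setminus S_1$ are trivial, and those of $S_1$ all have the same nontrivial class. Replacing $\tau_\ell$ by a power prime to $p$ gives $(b)$.
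\end{proof}

\subsection{The $p$-adic $L$-function as a determinant}

Let $A_S$ be the Galois group of the compositum of the subfields of degree $p$ of the fields $\Q(\mu_q)$, $q\in S$. It is an $\F_p$-vector space with basis $(\tau_q)_{q\in S}$, and we view its characters as primitive Dirichlet characters. To such a character $\chi$ we attach the ring homomorphism
$$\eta=\eta_\chi:\Z_p[[F_S]]\longrightarrow\OO[[T]],\qquad \gamma\mapsto1+T,\quad\tau_q\mapsto\chi(\tau_q).$$
Put $\Lambda=\Z_p[[T]]$. We use two classical results. The first is the construction of $L_p(s,\chi)$ from the regularized Bernoulli measure \cite[\S 7.2 and \S 12.2]{Wbook}. The second is the main conjecture, proved by Mazur and Wiles \cite{MW}, in the form of \cite[Theorem 1.3]{Wiles}.

\begin{theo}\label{theo_MC}
$(i)$ For the trivial character, define $H_1$ by the formula of the introduction; then $TH_1\in\Lambda^\times$. There is an element $\Theta\in\Lambda[A_S]$ such that, for every character $\chi$ of $A_S$,
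$$\chi(\Theta)=TH_\chi\prod_{q\in S,\ \chi(\tau_q)=1}\big(1-q^{-1}\chi(q)(1+T)^{a_q}\big).$$

$(ii)$ Let $\chi\neq1$ cut out the field $K$. Let $\mathfrak X_K$ be the Galois group of the maximal abelian pro-$p$ extension of $K\Q_\infty$ unramified outside $p$. Then $\mathfrak X_K\otimes_\chi\OO[1/p]$ is a torsion module over $\OO[[T]][1/p]$, where $\gamma$ acts as $1+T$, and its characteristic ideal is generated by $H_\chi$.
\end{theo}

For a nonempty subset $\Sigma\subset S$, let $\chi_\Sigma$ be the character that sends $\tau_q$ to $\zeta$ if $q\in\Sigma$, and to $1$ otherwise. Given $\ell_0\in\Sigma$, and with $\eta=\eta_{\chi_\Sigma}$, define a matrix $C=(C_{q,s})_{q,s\in\Sigma}$ by
$$C_{q,\ell_0}=\eta\Big(\frac{\partial\sigma_q}{\partial\gamma}\Big),\qquad
C_{q,s}=-\pi\,\eta\Big(\frac{\partial\sigma_q}{\partial\tau_s}\Big)+\delta_{q,s}\big(\eta(\sigma_q)-1\big)\quad(s\neq\ell_0).$$
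What matters in the next statement is that a single unit $u$ serves for all $\Sigma$.

\begin{prop}\label{prop_det}
Fix $S$ and the lifts $\sigma_q$. There is a unit $u\in\Lambda[A_S]^\times$ such that, for all $\ell_0\in\Sigma\subset S$,
$$H_{\chi_\Sigma}=\chi_\Sigma(u)\cdot\prod_{q\in S\setminus\Sigma}(-q)\cdot\det C .$$
\end{prop}

\begin{proof}
Let $M\in\Lambda[A_S]$ be the determinant of the image of the matrix $(\partial\omega_q/\partial\tau_s)_{q,s\in S}$. Let $\chi$ be any character of $A_S$, and let $\Sigma$ be the set of primes dividing its conductor. For any Fox derivative $\partial$ we have
\begin{equation}\label{eq_Fox}
\eta(\partial\omega_q)=\big(1-\chi(\tau_q)\big)\,\eta(\partial\sigma_q)+\Big(\eta(\sigma_q)-\sum_{b=0}^{q-1}\chi(\tau_q)^b\Big)\,\partial\tau_q .
\end{equation}
The sum over $b$ equals $1$ if $q\in\Sigma$, and $q$ otherwise. In particular a row $q\notin\Sigma$ is zero off the diagonal, so that
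$$\chi(M)=M_\chi\prod_{q\in S\setminus\Sigma}\big(\chi(q)(1+T)^{a_q}-q\big),\qquad M_\chi=\det\big(\eta(\partial\omega_q/\partial\tau_s)\big)_{q,s\in\Sigma}.$$

Suppose that $\chi\neq1$ cuts out $K$. We claim that $M_\chi$ and $TH_\chi$ generate the same ideal of the principal ring $\Lambda'=\OO[[T]][1/p]$. Let $\mathcal G=\Gal(K\Q_\infty/\Q)$, and let $\mathcal N$ be the kernel of $G_\Sigma\to\mathcal G$. The images in $F_\Sigma$ of the $\omega_q$, $q\in\Sigma$, present $G_\Sigma$. The cokernel $\mathcal Y$ of their Fox matrix over $\Z_p[[\mathcal G]]$ is an extension of the augmentation ideal by $\mathcal N^{ab}$ \cite[\S 5.6]{NSW}. Extend scalars along the flat map $\eta:\Z_p[[\mathcal G]]\to\Lambda'$. The augmentation ideal becomes $\Lambda'$. The kernel of $\mathcal N^{ab}\to\mathfrak X_K$ becomes zero, because it is generated by the elements $\tau_q^p$, $q\in\Sigma$, and $\tau_q-1$ kills $\tau_q^p$. By Theorem \ref{theo_MC}$(ii)$, the maximal minors of the Fox matrix thus generate $H_\chi\Lambda'$. On the other hand, its columns satisfy
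$$T\,\eta(\partial\omega_q/\partial\gamma)+\sum_{s\in\Sigma}\big(\chi(\tau_s)-1\big)\,\eta(\partial\omega_q/\partial\tau_s)=0,$$
so these minors are $M_\chi$ and the $\pm(\chi(\tau_s)-1)M_\chi/T$. This proves the claim.

For every $\chi$, the series $\chi(\Theta)$ and $\chi(M)$ are congruent modulo $\pi$ to their values at the trivial character. Modulo $\pi$, both are therefore unit multiples of $\prod_{q\in S}((1+T)^{a_q}-1)$, which is nonzero. With the claim, and with Theorem \ref{theo_MC}$(i)$ when $\chi=1$, this shows that $\chi(\Theta)/\chi(M)\in\OO[[T]]^\times$. By Fourier inversion, $u=\Theta/M$ lies in $\Lambda[A_S][1/p]$. Now $M$ is not a zero divisor modulo $p$, because its augmentation in $\F_p[[T]]$ is nonzero and $A_S$ is a $p$-group. Since $uM$ is integral, so is $u$. It is a unit, because $\Lambda[A_S]$ is local and the augmentation of $u$ is a unit.

The equality $\Theta=uM$ now gives $TH_\chi=\chi(u)M_\chi\prod_{q\in S\setminus\Sigma}(-q)$. Finally take $\chi=\chi_\Sigma$, and add all the other columns of $M_\chi$ to the column $\ell_0$. By \eqref{eq_Fox}, its entry in the row $q$ becomes
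$$\eta(\sigma_q)-1-\pi\sum_{s\in\Sigma}\eta(\partial\sigma_q/\partial\tau_s)=T\,\eta(\partial\sigma_q/\partial\gamma).$$
Hence $M_\chi=T\det C$.
\end{proof}

\subsection{A combinatorial lemma}

The following is a simple form of the principle of Smith \cite{Smith} mentioned in the introduction.

\begin{lemm}\label{lemm_random}
Let $j\geq0$ and $k,L\geq1$. There is an integer $n$ with the following property. Let $\Omega$ be a product of $j+1$ sets with $n$ elements each, and let $h_0:\Omega\to(\Z/p^k)^L$ be any map. Then there is a map $\Phi:\Omega\to\F_p$ such that, whenever $h_1,\dots,h_L:\Omega\to\Z/p^k$ are maps each of which is independent of at least one coordinate, some fiber of $(h_0,h_1,\dots,h_L)$ is mapped onto $\F_p$ by $\Phi$.
\end{lemm}

\begin{proof}
There are at most $\big((j+1)p^{kn^j}\big)^L$ tuples $(h_1,\dots,h_L)$. For each of them choose a largest fiber of $(h_0,\dots,h_L)$; it has at least $n^{j+1}p^{-2kL}$ elements. The probability that a uniformly random $\Phi$ fails to be surjective on one of the chosen fibers is at most
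$$\big((j+1)p^{kn^j}\big)^L\cdot p\,(1-1/p)^{n^{j+1}p^{-2kL}},$$
and this tends to $0$ as $n\to\infty$.
\end{proof}

\section{Proof of the main results}\label{section_proofs}

\subsection{Proof of Theorem \ref{TheoremA}}

We prove the following more precise statement.

\begin{theo}\label{maintheo}
Let $g=\sum g_nT^n\in\OO[[T]]$ and $k\geq1$. There is a character $\chi$ of order $p$, whose conductor is a product of $t=2+k^2(k+1)/2$ admissible primes, such that the coefficients $c_n$ of $\LL_\chi$ satisfy
$$c_n\in g_n+\pi^k\OO\quad\text{for }n<k,\qquad\qquad|c_n|\leq|\pi|^{-n/2k}\quad\text{for all }n.$$
\end{theo}

For $|z|<|\pi|^{1/2k}$ these two conditions give
\begin{equation}\label{eq_estimate}
|\LL_\chi(z)-g(z)|\leq\max\big(|\pi|^k,\ |\pi|^{-1/2}|z|^k\big),
\end{equation}
and Theorem \ref{TheoremA} follows by letting $k$ tend to infinity.

\medskip

Fix $k$, and put $N=2k$, $m=k^2$ and $R=\OO[T]/(\pi^k,T^k)$. A power series over $\OO[1/p]$ whose first $k$ coefficients are integral has an image in $R$. We always write an index $0\leq i<m$ as
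$$i=jk+a,\qquad 0\leq j,a<k .$$
Let $I_i$ be the ideal $(\pi^{j+1},\pi^jT^a)$ of $R$, and let $I_m=0$. Then $I_0=R$, and $I_i/I_{i+1}$ is an $\F_p$-line spanned by $\pi^jT^a$. We will use a block of $j+1$ primes to adjust $\LL_\chi$ in $I_i/I_{i+1}$. Call a word $W$ \emph{short} if $|W|\leq k$ and $\deg W\leq k$.

\subsubsection*{Step 1. The auxiliary primes}

Define integers $n_0,\dots,n_{m-1}$ successively. Given $n_0,\dots,n_{i-1}$, put
$$z_i=t+k(n_0+\dots+n_{i-1}),\qquad L_i=(z_i+2)^{2k+2},$$
and let $n_i$ be the integer given by Lemma \ref{lemm_random} for $j$, $k$ and $L_i$.

In the set $\mathcal P$ of Lemma \ref{lemm_unlinked}, choose pairwise disjoint subsets $P_{i,0},\dots,P_{i,j}$ with $n_i$ elements each, for all $0\leq i<m$. Put
$$\Omega_i=P_{i,0}\times\dots\times P_{i,j}.$$
We say that the primes of these sets belong to the \emph{block} $i$ and have \emph{level} $j$. Let $P$ be the union of all the blocks, and $P_{<i}$ the union of the blocks of index less than $i$. The primes of the sets $P_{i,0}$ with $i\geq1$ are said to be of \emph{type $1$}. All the other primes of $P$ are of \emph{type $0$}.

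By Lemma \ref{lemm_Cheb}, applied with $f=\gamma$, there is an admissible prime $\ell_0\notin P$ such that $a_{\ell_0}\in\Z_p^\times$, and such that $\lk(r,\ell_0)$ is $1$ for $r$ of type $0$ and $0$ for $r$ of type $1$. Put $S'=P\cup\{\ell_0\}$, and fix lifts $\sigma_q\in F_{S'}$ for $q\in S'$.

\subsubsection*{Step 2. The last prime}

Fix $i$, and let $Z$ be a set of primes that contains no prime of the block $i$. A \emph{template over $Z$} is a pair $(q;W)$, with $W$ short, in which $q$ and the indices of the letters $Y_s$ of $W$ are either elements of $Z$ or variables $y_0,\dots,y_j$. Substituting the coordinates of $y\in\Omega_i$ for the variables, a template gives a function
$$\Omega_i\to\Z/p^k,\qquad y\mapsto\varepsilon(q;W).$$
There are fewer than $L_i$ templates over $P_{<i}$. Let $h_0$ be the list of their functions, completed by zeros, and let $\Phi_i:\Omega_i\to\F_p$ be the map that Lemma \ref{lemm_random} attaches to $h_0$. We regard its values as integers between $0$ and $p-1$.

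For $y\in\Omega_i$, start from $\tau_{y_0}$, apply $w\mapsto[\tau_{y_h},w]$ for $h=1,\dots,j$ in turn, and then apply $w\mapsto[\gamma,w]$ $a$ times. Call the result $w_y$, and put
$$f=\prod_{0\leq i<m}\ \prod_{y\in\Omega_i}w_y^{\Phi_i(y)}\in F_{S'},$$
in any order. Let $U\subset F_{S'}$ consist of the elements that map into $\Gamma^{p^N}$ and whose Magnus coefficients at the nonempty words of length at most $2k$ are divisible by $p^k$. This is an open normal subgroup.

Lemma \ref{lemm_Cheb} gives an admissible prime $\ell_1\notin S'$ whose Frobenius in $G_{S'}$ comes from $fU$, and such that $\lk(r,\ell_1)$ is $1$ for $r$ of type $1$ and $0$ for $r$ of type $0$. Put $S=P\cup\{\ell_0,\ell_1\}$. By Lemma \ref{lemm_lift} we can choose the lifts $\sigma_q\in F_S$ so that $\sigma_{\ell_1}$ maps into $fU$, and so that the others map to the lifts fixed in Step 1. The functions used to define $\Phi_i$ are then unchanged. Note that $p^N$ divides $a_q$ for every $q\in S$ other than $\ell_0$.

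For $y\in\Omega_i$ and $0\leq h\leq j$, let $\mathcal W(y,h)$ be the set of short words of weight $j+1$ that contain each of $Y_{y_0},\dots,Y_{y_j}$ and end with $Y_{y_h}$.

\begin{lemm}\label{lemm_top}
In $\F_p[T]/(T^k)$ we have
$$\sum_{W\in\mathcal W(y,h)}\varepsilon(\ell_1;W)\,T^{\deg W}=
\begin{cases}\Phi_i(y)T^a&\text{if }h=0,\\-\Phi_i(y)T^a&\text{if }h=1,\\0&\text{if }h\geq2.\end{cases}$$
Moreover, for $r$ in the block $i$, the series $\xi(\ell_1,r)$ is congruent modulo $T^k$ to $\Phi_i(r)T^a$ if $j=0$, and to $0$ if $j\geq1$.
\end{lemm}

\begin{proof}
The words involved are short and do not contain $Y_{\ell_1}$, so we may replace $\sigma_{\ell_1}$ by $f$. The element $w_y$ becomes trivial when any one of the $\tau_{y_h}$ is set equal to $1$. Hence every nonconstant monomial of $w_y$ contains each of $Y_{y_0},\dots,Y_{y_j}$, and it contains no other letter $Y_s$. It follows that the coefficient in $f$ of a word of $\mathcal W(y,h)$ is $\Phi_i(y)$ times its coefficient in $w_y$. It also follows that, if $r$ has level at least $1$, no monomial of $f$ of weight $1$ contains $Y_r$.

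Now send $\gamma$ to $1+T$ and every $\tau_s$ to $1+Y$, where $T$ and $Y$ commute. After this substitution, $\partial[v,w]=(1-w)\partial v+(v-1)\partial w$. So $\partial w_y/\partial\tau_{y_h}$ becomes $T^aY^j$, $-T^aY^j$ or $0$, according as $h=0$, $h=1$ or $h\geq2$. Taking the coefficient of $Y^j$ gives the formula. For $j=0$ it is the assertion on $\xi(\ell_1,r)$.
\end{proof}

\subsubsection*{Step 3. The matrix}

Let $x=(x_0,\dots,x_{m-1})\in\Omega_0\times\dots\times\Omega_{m-1}$. Let $\Sigma(x)$ consist of $\ell_0$, $\ell_1$ and the primes occurring in $x$; it has $t$ elements. Write $\chi_x=\chi_{\Sigma(x)}$ and $\LL(x)=\LL_{\chi_x}$. Let $B=B(x)$ be obtained from the matrix $C$ of Proposition \ref{prop_det} by dividing by $\pi$ every row except the row $\ell_0$. Then
\begin{equation}\label{eq_L}
\LL(x)=\chi_x(u)\cdot\prod_{q\in S\setminus\Sigma(x)}(-q)\cdot\det B(x).
\end{equation}
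The image in $R$ of the middle factor is a sign that does not depend on $x$.

Put $\nu=((1+T)^{p^N}-1)/T$. For $q\neq\ell_0$ the series $(1+T)^{a_q}-1$ is divisible by $T\nu$, so the row $q$ of $C$ has entries in the ideal $(\pi,\nu)$. Hence $B$ has entries in $\OO[[T]][\nu/\pi]$. As $\nu$ is a product of $N$ elements of $(p,T)$, its $n$-th coefficient is divisible by $p^{N-n}$ for $n<N$. This has two consequences. First, $\nu/\pi$ belongs to the ring of the series $\sum c_nT^n$ with $|c_n|\leq|\pi|^{-n/N}$ for all $n$. So does $\LL(x)$, and this is the bound required in Theorem \ref{maintheo}. Second, $\nu/\pi$ maps to $0$ in $R$, so $B$ and $\LL(x)$ have images in $R$.

It remains to find $x$ such that $\LL(x)=g$ in $R$. From now on we compute in $R$. For $q\neq\ell_0$ and $s\neq\ell_0$ we have
\begin{align}
B_{q,\ell_0}&=\sum_{W\text{ ends with }X,\ |W|\geq1}\varepsilon(q;W)\,\pi^{|W|-1}T^{\deg W-1},\label{eq_B1}\\
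B_{q,s}&=-\sum_{W\text{ ends with }Y_s}\varepsilon(q;W)\,\pi^{|W|-1}T^{\deg W}+\delta_{q,s}\,\frac{\zeta^{e_q}-1}{\pi}.\label{eq_B2}
\end{align}
Here $W$ runs over the short words in $X$ and the $Y_r$ with $r\in\Sigma(x)$, and $e_q=\sum_{r\in\Sigma(x)}\varepsilon(q;Y_r)$. The entries of the row $\ell_0$ are similar sums over short words, in which $\varepsilon(\ell_0;W)$ is multiplied by $\pi^{|W|}$.

By Lemmas \ref{lemm_unlinked} and \ref{lemm_top} and our choice of linking numbers, the reduction of $B$ modulo $\pi$ has the following shape, where $r$ and $r'$ denote primes occurring in $x$.
\begin{enumerate}
\item[$(a)$] $B_{\ell_0,\ell_0}\equiv((1+T)^{a_{\ell_0}}-1)/T$ is a unit, and the rest of the row $\ell_0$ is zero.
\item[$(b)$] $B_{r,r'}\equiv0$ for $r\neq r'$. Since $e_r\equiv\varepsilon(r;Y_r)+1$ modulo $p$, the entry $B_{r,r}\equiv1+\varepsilon(r;Y_r)-\xi(r,r)$ is congruent to $1$ modulo $T$.
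\item[$(c)$] $B_{r,\ell_1}\equiv-\xi(r,\ell_1)$. Its constant term is $-1$ if $r$ is of type $1$, and $0$ if $r$ is of type $0$.
\item[$(d)$] For $r$ in the block $i$, we have $B_{\ell_1,r}\equiv-\Phi_i(r)T^a$ if $j=0$, and $B_{\ell_1,r}\equiv0$ if $j\geq1$.
\item[$(e)$] $B_{\ell_1,\ell_1}\equiv e_{\ell_1}-\xi(\ell_1,\ell_1)$ is the sum of $\Phi_0(x_0)$ and of a term independent of $x$.
\end{enumerate}
From $(a)$ and $(b)$ we obtain
\begin{equation}\label{eq_arrow}
\det B\equiv D\cdot\Big(B_{\ell_1,\ell_1}-\sum_r\frac{B_{\ell_1,r}B_{r,\ell_1}}{B_{r,r}}\Big)\pmod\pi,\qquad D=B_{\ell_0,\ell_0}\prod_rB_{r,r}.
\end{equation}
This formula holds whatever the entries of the row $\ell_1$ are, so it also gives the cofactors of that row. Note that $D\equiv a_{\ell_0}$ modulo $(\pi,T)$.

\subsubsection*{Step 4. Changing one block}

\begin{prop}\label{prop_key}
Fix $i$ and $x_{i+1},\dots,x_{m-1}$. There are a subset $\Omega'\subset\Omega_i$ with $\Phi_i(\Omega')=\F_p$ and a constant $c\in\F_p^\times$ with the following property. Let $x_0,\dots,x_{i-1}$ be arbitrary, let $y,y'\in\Omega'$, and let $x$ and $x'$ be the points obtained by taking $y$ and $y'$ as $i$-th component. Then
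$$\LL(x')-\LL(x)\equiv c\,\big(\Phi_i(y')-\Phi_i(y)\big)\,\pi^jT^a\pmod{I_{i+1}}.$$
\end{prop}

\begin{proof}
Let $Z_+$ consist of $\ell_0$, $\ell_1$ and the primes occurring in $x_{i+1},\dots,x_{m-1}$, and put $Z=P_{<i}\cup Z_+$. Expand the unit of Proposition \ref{prop_det} as
$$u=\sum_{b,\mathbf d}u_{b,\mathbf d}\,T^b\prod_{s\in S}(\tau_s-1)^{d_s},\qquad u_{b,\mathbf d}\in\Z_p,\quad0\leq d_s<p .$$
Consider the following functions from $\Omega_i$ to $\Z/p^k$:
\begin{itemize}
\item the functions of the templates over $Z$ that omit at least one of the variables;
\item the functions $y\mapsto u_{b,\mathbf d}$, where $b<k$, and $\mathbf d$ is a multi-index on $Z\cup\{y_0,\dots,y_j\}$ with $\sum d_s\leq j$.
\end{itemize}
Each of them is independent of at least one coordinate. Since $|Z|+j+1\leq z_i$, their number is at most $z_i(z_i+2)^{2k}+k(z_i+1)^k\leq L_i$. By the choice of $\Phi_i$, there is a set $\Omega'$ with $\Phi_i(\Omega')=\F_p$ on which these functions, and those of all the templates over $P_{<i}$, are constant.

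Let $y,y'\in\Omega'$ and put $\Delta=\Phi_i(y')-\Phi_i(y)$. The units $\chi_x(u)$ and $\chi_{x'}(u)$ are congruent modulo $\pi^{j+1}$, and their residue modulo $(\pi,T)$ depends only on $u$. By \eqref{eq_L}, it is enough to prove that
\begin{equation}\label{eq_goal}
\det B(x')-\det B(x)\equiv\pm\,a_{\ell_0}\,\Delta\,\pi^jT^a\pmod{I_{i+1}},
\end{equation}
with a sign that depends only on $i$. We identify the index sets of the two matrices by matching $y_h$ with $y'_h$.

\medskip

Suppose first that $j=0$, so that $y$ and $y'$ are single primes. We use \eqref{eq_arrow}. By $(b)$, the entry $B_{y,y}$ is determined modulo $\pi$ by templates that involve only the variable $y_0$. Hence $D$ is the same modulo $\pi$ for $x$ and $x'$, and so are the terms $r\neq y$ of the sum. If $a=0$, then $y$ and $y'$ are of type $0$. The term $r=y$ vanishes modulo $T$ by $(c)$, and $B_{\ell_1,\ell_1}$ increases by $\Delta$ by $(e)$. If $a\geq1$, then $y$ and $y'$ are of type $1$. The entry $B_{\ell_1,\ell_1}$ does not change, and by $(b)$, $(c)$ and $(d)$ the term $r=y$ is $\Phi_i(y)T^a$ modulo $T^{a+1}$. In both cases \eqref{eq_goal} holds.

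\medskip

Suppose now that $j\geq1$. Let $(q;W)$ be a template over $Z$ that takes different values at $y$ and $y'$. It involves all the $j+1$ variables and at least one prime of $Z_+$, so $|W|\geq j+1\geq2$. In particular the numbers $e_q$ do not change modulo $p$, and the row $\ell_0$ does not change modulo $\pi^{j+1}$. By \eqref{eq_B1} and \eqref{eq_B2}, this template affects another row modulo $\pi^{j+1}$ only if $|W|=j+1$. In that case it involves exactly one prime besides the variables, and the letter $Y_q$ does not occur in $W$.

Consequently $B(x')\equiv B(x)+\pi^jE$ modulo $\pi^{j+1}$, for a matrix $E$ with zero diagonal whose nonzero rows are indexed by $\ell_1$ or by primes of the blocks $i,\dots,m-1$. As $2j\geq j+1$, we get
$$\det B(x')-\det B(x)\equiv\pi^j\sum_{q\neq s}E_{q,s}\,\mathrm{Cof}_{q,s}\pmod{\pi^{j+1}},$$
where $\mathrm{Cof}_{q,s}$ denotes the cofactor of $B(x)$ modulo $\pi$.

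A prime $q$ of the blocks $i,\dots,m-1$ has level at least $1$. By $(a)$, $(b)$ and $(d)$, the column $q$ is then zero modulo $\pi$ off the diagonal, so $\mathrm{Cof}_{q,s}=0$ for all $s\neq q$. Thus only the row $\ell_1$ contributes. In this row, the words that change involve exactly the primes $y_0,\dots,y_j$, so $E_{\ell_1,s}=0$ unless $s$ is $\ell_0$ or one of the $y_h$. We have $\mathrm{Cof}_{\ell_1,\ell_0}=0$ by $(a)$. By \eqref{eq_B2} and Lemma \ref{lemm_top}, we have modulo $\pi$
$$E_{\ell_1,y_0}\equiv-\Delta T^a,\qquad E_{\ell_1,y_1}\equiv\Delta T^a,\qquad E_{\ell_1,y_h}\equiv0\quad(h\geq2).$$
Finally $\mathrm{Cof}_{\ell_1,r}=-DB_{r,\ell_1}/B_{r,r}$ by \eqref{eq_arrow}. Modulo $T$, this is $a_{\ell_0}$ for $r=y_0$, which is of type $1$, and $0$ for $r=y_1$, which is of type $0$. This proves \eqref{eq_goal}.
\end{proof}

\subsubsection*{Step 5. Conclusion}

We prove the following assertion by induction on $i=0,\dots,m$:
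$$\text{for all }x_i,\dots,x_{m-1},\text{ there are }x_0,\dots,x_{i-1}\text{ such that }\LL(x)\equiv g\pmod{I_i}.$$
It is trivial for $i=0$. Assume it for some $i<m$, and let $x_{i+1},\dots,x_{m-1}$ be given. Take $\Omega'$ as in Proposition \ref{prop_key}, and pick $y\in\Omega'$. By the induction hypothesis with $x_i=y$, there are $x_0,\dots,x_{i-1}$ and $\beta\in\F_p$ such that
$$\LL(x)\equiv g+\beta\,\pi^jT^a\pmod{I_{i+1}}.$$
Choose $y'\in\Omega'$ with $c\,(\Phi_i(y')-\Phi_i(y))=-\beta$. Then $\LL(x')\equiv g$ modulo $I_{i+1}$, which is the assertion for $i+1$.

For $i=m$ we obtain a point $x$ with $\LL(x)=g$ in $R$. This proves Theorem \ref{maintheo}, and hence Theorem \ref{TheoremA}. \qed

\subsection{Proof of Theorem \ref{TheoremB}}

Let $g\in\OO[T]$ be distinguished, and let $(\chi_k)$ be given by Theorem \ref{TheoremA}. Recall that two analytic functions $g$ and $g'$ on a closed disc of $\C_p$ have the same number of zeros there as soon as $\|g'-g\|<\|g\|$ for the supremum norm. Apply this to a disc $|T|\leq\rho<1$ containing all the roots of $g$, and to an arbitrarily small disc around each root. For $k$ large, $H_{\chi_k}$ has exactly $\deg g$ zeros in $|T|\leq\rho$, and as $k\to\infty$ these converge to the roots of $g$, with multiplicities. They form a Galois stable multiset over $\Q_p(\zeta)$. So they are the roots of a distinguished polynomial of $\OO[T]$, which divides $H_{\chi_k}$ and tends to $g$. This proves $(i)$.

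Every element of the open unit disc that is algebraic over $\Q_p$ is a root of a distinguished polynomial, and such elements are dense. Hence $(i)$ implies $(ii)$. Lastly, $s\mapsto(1+p)^{1-s}-1$ is a homeomorphism from $|s|<p^{(p-2)/(p-1)}$ onto $|T|<|\pi|$, so $(ii)$ implies $(iii)$. \qed

\section{Some remarks}\label{section_remarks}

\subsection{Bernoulli numbers}

For $n\geq1$ divisible by $p-1$, one has $L_p(1-n,\chi)=-(1-\chi(p)p^{n-1})B_{n,\chi}/n$. By \eqref{eq_estimate}, the character of Theorem \ref{maintheo} satisfies
$$-\big(1-\chi(p)p^{n-1}\big)\,\frac{B_{n,\chi}}{n\,\pi^{t-1}}\equiv g\big((1+p)^n-1\big)\pmod{\pi^k}$$
for all these $n$ simultaneously. Thus any sequence that is interpolated by an element of $\OO[[T]]$ is, to any given precision, the sequence of normalized Bernoulli numbers of a single character of order $p$.

\subsection{Iwasawa modules}

By Theorem \ref{theo_MC}$(ii)$, Theorem \ref{TheoremB} can be read on the modules $\mathfrak X_K$. As $K$ runs over the cyclic fields of degree $p$ unramified at $p$, the eigenvalues of $\gamma$ on $\mathfrak X_K\otimes\C_p$ are dense in the disc $|z-1|<1$. The Leopoldt conjecture for $K$ says that $1$ is not an eigenvalue. By the example of the introduction, it admits no uniform version of the form $|z-1|\geq\delta$, even in this family of abelian fields of fixed degree.

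\subsection{What is not covered}

The proof does not apply to $p=2$. Lemma \ref{lemm_Cheb} fails there, because quadratic reciprocity ties $\lk(r,\ell)$ to $\lk(\ell,r)$, whereas we need the first to be nonzero and the second to be zero. The method also says nothing about characters of order prime to $p$. Finally, Theorem \ref{maintheo} bounds the number of prime factors of the conductor but not their size, and it gives no equidistribution statement.

\end{document}
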